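\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{theoremz}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\toto}{\rightrightarrows}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\s}{\mathfrak s}
\newcommand{\id}{{\rm id}}
\newcommand{\pr}{{\rm pr}}
\renewcommand{\d}{{\rm d}}
\newcommand{\Hdef}{H^2_{\rm def}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Int}{Int}
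\DeclareMathOperator{\im}{im}

\begin{document}

\title{Rigidity and linearization of Lie algebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lie algebroid of a compact Lie groupoid is rigid under $C^1$-small perturbations when the source fibers have no real cohomology in degrees one and two. The proof solves an elliptic equation on each source fiber by the contraction principle. With the same method we describe the Lie algebroids of compact type, a class which is defined leaf by leaf and contains non-integrable examples. We show that they are central quotients of algebroids of source proper groupoids, we find all their small deformations over a compact base, and we prove a Linearization Theorem around invariant submanifolds whose hypotheses involve only first order data. For Poisson manifolds we obtain a local Torelli theorem and a short proof of Conn's theorem.
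\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the linearization and rigidity problems for Lie algebroids. For Lie groupoids much is known. Proper groupoids are linearizable \cite{wein2,zung}, the metrics of del Hoyo and Fernandes linearize them around any saturated submanifold \cite{dhf1}, and smooth deformations of compact groupoids are trivial \cite{cms,dhf2}. These results apply to a Lie algebroid only once it is known to come from a proper groupoid, and even integrability is not an open condition.

The infinitesimal problem was raised by Weinstein \cite{wein1}, with Conn's theorem \cite{conn} as its model. It has been solved at fixed points \cite{mz} and for Poisson structures \cite{cf3,cma,marcut1,fm}, by fast convergence methods or with the help of symplectic geometry. For the algebroid of a proper groupoid with 2-connected source fibers, Crainic and Moerdijk conjectured that the deformation cohomology $\Hdef$ vanishes \cite{cmo}, and this was proved by Arias Abad and Sch\"atz \cite{as}. As far as we know, the passage from this linear statement to actual rigidity has remained open. We carry it out here, and we also determine what happens when the second cohomology of the source fibers does not vanish.

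\smallskip

The idea is to look for a morphism \emph{from} the model algebroid $A$ \emph{to} its perturbation. In coordinates on the target, where the perturbed anchor and bracket have structure functions $\rho$ and $b$, a morphism is a pair $(f,\alpha)$ of a map and a 1-form on $A$ such that
$$\d f=\rho(f)\alpha,\qquad \d\alpha+\tfrac12\, b(f)(\alpha,\alpha)=0.$$
The perturbation enters only in the terms of order zero. The system is not elliptic on the base of $A$, but it becomes elliptic, up to gauge, on each source fiber of a groupoid integrating $A$. We solve it there by a contraction. The solution is unique, hence invariant under right translations, and so it descends to the base. No derivatives are lost. This gives our first main result.

\begin{theoremz}\label{thmz:rigidity}
Let $A$ be the Lie algebroid of a compact Lie groupoid whose source fibers $P_x$ satisfy $H^1(P_x;\R)=H^2(P_x;\R)=0$. Then every Lie algebroid structure which is $C^1$-close to $A$ is smoothly isomorphic to $A$.
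\end{theoremz}

The theorem is false for the $C^0$ topology, and it is false if either cohomological condition is dropped. The failure caused by $H^2$, however, can be described completely, provided that we allow non-integrable algebroids.

We say that a Lie algebroid $A$ is of {\bf compact type} if every leaf $L$ is compact with finite fundamental group, the isotropy Lie algebras admit invariant inner products, and the pullback of $A_L$ to the universal cover of $L$ has vanishing first cohomology. Over a point these are the compact semisimple Lie algebras. For an integrable algebroid the condition says that the simply connected source fibers are compact. The next result extends the theorems of Weyl and Myers to Lie algebroids.

\begin{theoremz}\label{thmz:structure}
A Lie algebroid is of compact type if and only if it is a quotient $\hat A/K$, where $\hat A$ is the algebroid of a source proper groupoid whose source fibers are simply connected with vanishing second real cohomology, and $K$ is a bundle of ideals which is central in the isotropy. A Lie algebroid over a compact manifold which has a metric of positive Ricci curvature is of compact type.
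\end{theoremz}

The extension $\hat A\to A$ is described by a $K$-valued 2-form $\omega$ on $A$, which can be chosen to vanish on the isotropy. Every equivariant bundle map $c:K\to\ker\rho$ then defines a new Lie algebroid, with the same anchor and with bracket
$$[a,b]_c=[a,b]+c(\omega(a,b)).$$
We call it a {\bf twist} of $A$. There are no other small deformations:

\begin{theoremz}\label{thmz:moduli}
Let $A$ be a Lie algebroid of compact type over a compact manifold. Every Lie algebroid structure which is $C^1$-close to $A$ is isomorphic to a twist of $A$. If $A$ is the algebroid of a compact groupoid with simply connected source fibers, then the twists form a vector space isomorphic to $\Hdef(A)$, and $A$ is rigid if and only if $\Hdef(A)=0$.
\end{theoremz}

In particular, compact type is an open condition over a compact base, and the singular foliation of such an algebroid cannot be changed by a small perturbation of the algebroid. Twists are also the only obstruction to linearization:

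\begin{theoremz}\label{thmz:linear}
Let $A$ be a Lie algebroid and let $S$ be an embedded invariant submanifold such that $A_S$ is of compact type. Then $A$ is isomorphic around $S$ to a twist of its linear model $A_S\ltimes\nu(S)$. If $A_S$ is the algebroid of a source proper groupoid with simply connected source fibers $P_x$, then $A$ is linearizable around $S$ if and only if it is integrable around $S$, and this is always the case when $H^2(P_x;\R)=0$ for all $x$.
\end{theoremz}

Here $S$ need not be compact. Among the special cases of the results below are:
\begin{itemize}
\item the stability theorem of Epstein--Rosenberg and Hamilton for compact foliations \cite{er,hamilton},
\item the linearization theorem of Monnier and Zung for Lie algebroids at a fixed point with compact semisimple isotropy \cite{mz},
\item Conn's linearization theorem for Poisson structures \cite{conn}.
\end{itemize}
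For a compact Poisson manifold whose cotangent algebroid is of compact type we prove that $C^2$-close Poisson structures have the same leaves up to diffeomorphism, and are determined by the cohomology classes of their leafwise symplectic forms (Theorem \ref{thm:torelli}). The closest earlier results are M\u{a}rcu\c{t}'s rigidity theorem \cite{marcut1}, which assumes $H^2(P_x;\R)=0$ and closeness of a number of derivatives that grows with the dimension, and his description of the deformations of Lie--Poisson spheres \cite{marcut2}. The rigidity theorem of \cite{marcut1} does not require simply connected source fibers, so it is not contained in ours.

\smallskip

Several ingredients come from earlier work. Hodge theory along the source fibers is the basis of the Tame Vanishing Lemma of \cite{marcut1}, where it feeds a Nash--Moser iteration. Elliptic theory on a single leaf is used in \cite{cf2} to prove the stability of that leaf. Solving a gauge-fixed equation and then invoking a Bianchi identity is Kuranishi's method \cite{kuranishi}, and approximate Maurer--Cartan forms on a compact manifold were corrected by elliptic methods in \cite{mr}. In the transitive case, integrable extensions of non-integrable algebroids were constructed in \cite{aa}.

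\section{Stability of morphisms}

In this section we prove that suitable morphisms out of the algebroid of a source proper groupoid survive a perturbation of their target. All later results rest on this fact.

\subsection{Background and conventions}

Manifolds and Lie groupoids are Hausdorff and second countable, except that the word \emph{integrable} has its usual meaning, which allows non-Hausdorff groupoids. Simply connected spaces are connected. We use freely Lie's second theorem: morphisms and representations of an algebroid integrate to any integration with simply connected source fibers. See \cite{cf1,mackenzie} for the basic theory.

Let $A\to M$ be a Lie algebroid, with anchor $\rho$ and de Rham complex $(\Omega(A),\d)$. We write $\g_x=\ker\rho_x$ and $\nu_x=T_xM/\im\rho_x$. Along a leaf $L$ these spaces form the adjoint and the normal representation of $A_L$. A bundle map $u:A\to B$ is a {\bf morphism} if $u^*$ commutes with $\d$. This can be checked over one leaf of $A$ at a time. The {\bf $C^k$ topology} on the Lie algebroid structures on a fixed vector bundle is the $C^k$ topology on the structure functions of the anchor and the bracket in local frames. All structures and morphisms are smooth.

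A Lie groupoid $G\toto M$ is {\bf source proper} if $s:G\to M$ is proper. Then $s$ is locally trivial, and every neighborhood of a saturated set contains a saturated open neighborhood. We write $P_x=s^{-1}(x)$. Right translation to the units defines the {\bf Maurer--Cartan form}
$$\theta_x:TP_x\to A,$$
a morphism covering $t$ which is a fiberwise isomorphism. An arrow $g$ from $x$ to $y$ gives a diffeomorphism $R_g:P_y\to P_x$ with $\theta_x\circ\d R_g=\theta_y$.

\begin{definition}
A Lie algebroid is {\bf 2-acyclic} if it is the algebroid of a source proper groupoid whose source fibers are simply connected and have $H^2(P_x;\R)=0$.
\end{definition}

If $A$ is 2-acyclic, so is its restriction to a saturated open set. So is the action algebroid $A\ltimes E$ of a representation $E$, since the action groupoid has the same source fibers.

\subsection{The equation for a morphism}\label{sub:equation}

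Let $u_0:A\to B$ be a morphism covering $f_0:M\to N$. Its {\bf deformation complex} $C^k(u_0)$ consists of the derivations $w:\Omega(B)\to\Omega(A)$ of degree $k-1$ along $u_0^*$, with differential
$$Dw=\d\circ w-(-1)^{k-1}w\circ\d.$$
For $u_0=\id_A$ this is the complex of \cite{cmo}, whose second cohomology is $\Hdef(A)$.

We need coordinates on the bundle maps near $u_0$. Put $E^0=f_0^*B$, $E^1=f_0^*TN$ and
$$V^k=(\wedge^kA^*\otimes E^0)\oplus(\wedge^{k-1}A^*\otimes E^1).$$
The exponential map of a metric on $N$ identifies a neighborhood $W\subset M\times N$ of the graph of $f_0$ with a neighborhood of the zero section of $E^1$. Parallel transport along geodesics, for some connection on $B$, identifies $B_y$ with $E^0_m$ for $(m,y)\in W$. Local frames of $E^1$ and $E^0$ thus give functions and 1-forms on the product $A\times B$ over $W$, which we denote collectively by $z^a$. Every form on $A\times B$ is locally a function $\Phi(z)$ of the $z^a$ with coefficients in $\wedge A^*$. We write $\partial_a$ for the left partial derivatives.

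A bundle map $u:A\to B$ whose base map has its graph in $W$ is determined by the forms $u^a=(\id,u)^*z^a$. Hence we can view it as a section $u=u_0+v$ of $V^1$. A derivation along $u^*$ extends uniquely to a derivation along $(\id,u)^*$ which kills $\Omega(A)$, and this has the form
$$\Phi\mapsto\sum_a w^a\wedge(\partial_a\Phi)(u).$$
So the derivations of degree $k-1$ are identified with the sections of $V^k$, for all $u$ at once.

Now let $B'$ be any Lie algebroid structure on the vector bundle $B$, and write $\d z^a=Q^a(z)$ for the differential of $A\times B'$. The $Q^a$ are affine expressions in the structure functions of $B'$, with fixed smooth coefficients. For $w\in\Gamma(V^k)$ define
\begin{equation}\label{eq:F}
F(u)^a=\d u^a-Q^a(u),\qquad
(D'_uw)^a=\d w^a-(-1)^{k-1}\sum_b w^b\wedge(\partial_bQ^a)(u).
\end{equation}
By the Leibniz rule these formulas are independent of the frames, so they define $F(u)\in\Gamma(V^2)$ and $D'_uw\in\Gamma(V^{k+1})$. When $B'=B$ and $u=u_0$ we have $D'_u=D$.

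\begin{lemma}\label{lem:equation}
With the above notation:
\begin{enumerate}[(i)]
\item $u:A\to B'$ is a morphism if and only if $F(u)=0$.
\item $D'_uF(u)=0$ for every $u$.
\item $D'_{u_0+v}-D$ is a bundle map. Its value at $m$ depends only on $v(m)$ and on the 1-jet of the structure functions of $B'$.
\item $F(u_0+v)=Dv+\Psi(v)$, where $\Psi$ is a smooth fiber-preserving map from a neighborhood of zero in $V^1$ to $V^2$. Its fiber derivative at $v$ is $D'_{u_0+v}-D$. It depends continuously on $B'$ for the $C^k$ topologies.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\d\circ(\id,u)^*-(\id,u)^*\circ\d$ is a derivation of degree one which kills $\Omega(A)$, and its components are the $F(u)^a$. This proves (i). Applying it to $Q^a$ and using $\d Q^a=\d^2z^a=0$ gives
$$\d(Q^a(u))=\sum_bF(u)^b\wedge(\partial_bQ^a)(u).$$
The left side is $-\d F(u)^a$, which proves (ii). Statements (iii) and (iv) are read off from \eqref{eq:F}, since the terms $\d w^a$ and $\d v^a$ cancel.
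\end{proof}

The cohomology of the deformation complex is easy to control when the domain is a tangent bundle.

\begin{lemma}\label{lem:sequence}
Let $u:TP\to B$ be a morphism covering $f$. Then $f^*\g$ and $f^*\nu$ are flat vector bundles over each component of $P$, and there is an exact sequence
$$H^1(C(u))\to H^0(P;f^*\nu)\to H^2(P;f^*\g)\to H^2(C(u))\to H^1(P;f^*\nu).$$
\end{lemma}

\begin{proof}
By \eqref{eq:F}, the differential on $\Omega^k(P;E^0)\oplus\Omega^{k-1}(P;E^1)$ consists, up to signs, of the anchor $\rho:E^0\to E^1$, a connection on each $E^i$, and a 2-form with values in $\Hom(E^1,E^0)$. It is the pullback of the adjoint representation up to homotopy of $B$ \cite{ac}. The equation $D^2=0$ shows that $\rho$ is parallel and that the connections induced on its kernel and cokernel are flat. They are the pullbacks of the adjoint and normal representations.

The subcomplex $C'=\Omega^\bullet(P;E^0)\oplus\Omega^{\bullet-1}(P;\im\rho)$ has quotient $\Omega^{\bullet-1}(P;f^*\nu)$. It contains $\Omega^\bullet(P;f^*\g)$, and the quotient of $C'$ by this subcomplex is acyclic, as one sees by filtering by form degree, because $\rho:E^0/\ker\rho\to\im\rho$ is invertible. The long exact sequence of $C'\subset C(u)$ gives the result.
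\end{proof}

\subsection{The Stability Theorem}

Let $A$ be the algebroid of a source proper groupoid $G\toto M$. We call a morphism $u_0:A\to B$ {\bf unobstructed} if $H^2(C(u_0\circ\theta_x))=0$ for every $x\in M$. By Lemma \ref{lem:sequence}, \emph{every} morphism out of a 2-acyclic algebroid is unobstructed.

\begin{theorem}\label{thm:stability}
Let $u_0:A\to B$ be an unobstructed morphism.
\begin{enumerate}[(a)]
\item Suppose that $M$ is compact. For every Lie algebroid structure $B'$ which is $C^1$-close to $B$ on a fixed compact neighborhood of $f_0(M)$ there is a morphism $u:A\to B'$. If $B'\to B$ in the $C^k$ topology, $k\geq1$, then $u\to u_0$ in the $C^k$ topology.
\item Let $B_\epsilon$ be a smooth family of Lie algebroid structures with $B_0=B$. There is a smooth family of morphisms $u_\epsilon$ from $A$ to $B_\epsilon$, defined over a saturated open neighborhood of $M\times0$ in $M\times\R$. Moreover, $u_\epsilon=u_0$ over every orbit over which $u_0$ is already a morphism to $B_\epsilon$.
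\end{enumerate}
\end{theorem}

\begin{proof}
The complex $C(u_0\circ\theta_x)$ consists of the sections of $t^*V^\bullet$ over $P_x$, and its differential $D_x$ is the pullback of $D$. Metrics on $A$, $E^0$ and $E^1$ give metrics on $P_x$ and on these bundles. The Laplacian $\Delta_x=D_xD_x^*+D_x^*D_x$ is invertible in degree two, and we put $h_x=D_x^*\Delta_x^{-1}$. By Proposition \ref{prop:green}, the $h_x$ are bounded on continuous sections, commute with right translations and depend smoothly on $x$. The function
$$\kappa(x)=\max\left(\|h_x\|_{C^0\to C^0},\ \|\Delta_x^{-1}\|_{L^2\to L^2}^{1/2}\right)$$
is continuous and constant on orbits.

Given a structure $B'$, call $x\in M$ \emph{good} if there is a $\delta>0$ with the following property. At every point $m$ of the orbit of $x$ the ball $|v|\leq\delta$ of $V^1_m$ lies in the domain of $\Psi$, and
\begin{equation}\label{eq:good}
\kappa(x)\,|\Psi(0_m)|<\delta/2,\qquad \kappa(x)\,|D'_{u_0+v}-D|<1/2\quad\text{for }|v|\leq\delta,
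\end{equation}
where the last norm is the operator norm on $V^1_m\oplus V^2_m$. Since $s$ is proper, the good points form a saturated open set. We construct a morphism over this set in three steps.

\smallskip

\emph{Step 1: solving on the source fibers.} Let $x$ be good. By \eqref{eq:good} and Lemma \ref{lem:equation}(iv), the map $v\mapsto-h_x\Psi(v)$ is a contraction which sends the closed $\delta$-ball of $C^0(P_x;t^*V^1)$ into its interior. Let $v_x$ be its fixed point:
\begin{equation}\label{eq:fixed}
v_x+h_x\Psi(v_x)=0.
\end{equation}
It does not depend on $\delta$, because the balls are nested. It is zero if $\Psi(0)=F(u_0)$ vanishes along the orbit of $x$.

\smallskip

\emph{Step 2: descent.} If $g$ is an arrow from $x$ to $y$, then $R_g^*$ carries equation \eqref{eq:fixed} for $x$ to the equation for $y$ and preserves norms. By uniqueness $v_x\circ R_g=v_y$. Hence, setting $v(y)=v_y(1_y)\in V^1_y$, we have
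$$v_x(g)=v(t(g)).$$
To see that $v$ is smooth, trivialize $s$ near a good point, with fiber $P$, in such a way that the units correspond to a fixed point $e\in P$. Trivialize $t^*V^\bullet$ in the direction of the base as well. Composition with a smooth map is a smooth operation on continuous sections over a compact space. So $(x,w)\mapsto w+h_x\Psi(w)$ is a smooth map between open sets of Banach spaces, and by \eqref{eq:good} its derivative in $w$ is invertible. By the implicit function theorem $x\mapsto v_x$ is smooth with values in $C^0$. Evaluation at $e$ is a bounded linear map, so $v$ is a smooth section of $V^1$.

\smallskip

\emph{Step 3: $u=u_0+v$ is a morphism.} Let $F_x$ be the pullback of $F(u)$ to $P_x$. By \eqref{eq:fixed},
$$F_x=D_xv_x+\Psi(v_x)=(1-D_xD_x^*\Delta_x^{-1})\Psi(v_x)=D_x^*D_x\Delta_x^{-1}\Psi(v_x),$$
so $D_x^*F_x=0$. By Lemma \ref{lem:equation}(ii) we have $DF(u)=(D-D'_u)F(u)$. Therefore, in $L^2$ norms,
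$$\|F_x\|^2\leq\kappa(x)^2\langle\Delta_xF_x,F_x\rangle=\kappa(x)^2\|D_xF_x\|^2\leq\tfrac14\|F_x\|^2,$$
and $F(u)=0$.

\smallskip

We now prove (a). For $B'=B$ we have $\Psi(0)=0$, and by compactness \eqref{eq:good} holds on all of $M$ with one small $\delta$. By Lemma \ref{lem:equation} it still holds, with this $\delta$, when $B'$ is $C^1$-close to $B$. This gives $u$. For the convergence, regard $\Psi$ as a variable in the Banach space of fiber-preserving $C^k$ maps on the closed $\delta$-disk bundle of $V^1$. The map $(\Psi,x,w)\mapsto w+h_x\Psi(w)$ is of class $C^k$, so $v(x)$ is a $C^k$ function of $(\Psi,x)$. It vanishes identically in $x$ when $B'=B$. Hence its $x$-derivatives up to order $k$ tend to zero uniformly as $B'\to B$.

For (b), run the three steps with $\epsilon$ as an extra parameter. The good pairs $(x,\epsilon)$ form a saturated open set which contains $M\times0$.
\end{proof}

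\subsection{First consequences}

Applying the theorem to the identity gives a slightly stronger form of Theorem \ref{thmz:rigidity}.

\begin{corollary}[Rigidity]\label{cor:rigidity}
Let $A$ be the algebroid of a compact Lie groupoid such that, for every $x$,
$$H^1(P_x;\R)\otimes\nu_x=0\qquad\text{and}\qquad H^2(P_x;\R)\otimes\g_x=0.$$
Then every structure $A'$ which is $C^1$-close to $A$ is isomorphic to $A$. The isomorphism tends to the identity in $C^k$ when $A'\to A$ in $C^k$, for each $k\geq1$.
\end{corollary}

\begin{proof}
The adjoint and normal actions of the groupoid trivialize the flat bundles $t^*\g$ and $t^*\nu$ over $P_x$. By Lemma \ref{lem:sequence} the identity of $A$ is unobstructed. Theorem \ref{thm:stability}(a) gives a morphism $A\to A'$ which is $C^1$-close to the identity, hence an isomorphism.
\end{proof}

For a foliation $\g_x=0$, and we recover the stability of foliations with compact holonomy groupoid whose generic leaf has vanishing first real cohomology \cite{er,hamilton}. The Hopf fibration of $S^3$, which is a limit of irrational flows, shows that the condition on $H^1$ is needed. The condition on $H^2$ is the subject of Section \ref{sub:nearby}. The topology cannot be weakened either:

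\begin{example}
Let $Y$ be a compact contractible 4-manifold whose boundary is not simply connected. By the h-cobordism theorem $\Sigma=\partial(Y\times D^4)$ is diffeomorphic to $S^7$. The group $SU(2)$ acts on it through $D^4\subset\mathbb H$, with fixed set $\partial Y$. Compare this with the linear action on $S^7\subset\R^4\oplus\mathbb H$, whose fixed set is $S^3$. Let $q\in S^3$. The closed hemisphere centered at $-q$ embeds equivariantly in $\Sigma$, and by the disk theorem this embedding extends to a diffeomorphism $S^7\to\Sigma$. We obtain an action on $S^7$ with fixed set diffeomorphic to $\partial Y$, which is the linear one outside a ball around $q$. Conjugating by conformal contractions towards $q$, we make its infinitesimal generators converge uniformly to the linear ones. So the 2-acyclic algebroid $\mathfrak{su}(2)\ltimes S^7$ is not $C^0$-rigid.
\end{example}

Next let $S\subset M$ be an embedded submanifold which is {\bf invariant} for $A$, meaning that the anchor is tangent to $S$. Then $A_S$ is a Lie algebroid which acts linearly on the normal bundle $\nu(S)$, and $A_S\ltimes\nu(S)$ is the {\bf linear model} of $A$ around $S$.

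\begin{proposition}\label{prop:extension}
Let $\hat A_S$ be a 2-acyclic algebroid over $S$, and let $\phi:\hat A_S\to A_S$ be a morphism covering the identity. Then $\phi$ extends to a morphism
$$\Phi:(\hat A_S\ltimes\nu(S))|_U\to A,$$
where $U$ is a saturated open neighborhood of $S$ in $\nu(S)$. The base map of $\Phi$ is an open embedding which induces the identity on $\nu(S)$.
\end{proposition}

\begin{proof}
Using a tubular neighborhood we may assume that $M=\nu(S)$ and that $A=\pr^*A_S$ as a vector bundle, where $\pr:\nu(S)\to S$ is the projection. Multiplication by $\epsilon$ lifts to a bundle map $m_\epsilon$ of $\pr^*A_S$. For $\epsilon\neq0$ let $A_\epsilon$ be the structure for which $m_\epsilon:A_\epsilon\to A$ is an isomorphism. In vector bundle coordinates $(x,y)$, and in a frame pulled back from $S$, the tangential and normal parts of its anchor and its bracket are given by
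$$\rho^{\rm tan}(x,\epsilon y),\qquad\epsilon^{-1}\rho^{\rm nor}(x,\epsilon y),\qquad b(x,\epsilon y).$$
Since $\rho^{\rm nor}(x,0)=0$, the family extends smoothly to $\epsilon=0$, and $A_0$ is the linear model. Every $A_\epsilon$ restricts to $A_S$.

The morphism $\phi$ induces $u_0:\hat A_S\ltimes\nu(S)\to A_0$, whose domain is 2-acyclic. Theorem \ref{thm:stability}(b) gives morphisms $u_\epsilon$ to $A_\epsilon$ which agree with $\phi$ over $S$. The pairs $(x,\epsilon)\in S\times\R$ at which $u_\epsilon$ is defined and its base map has invertible differential form a neighborhood of $S\times0$. Since the groupoid of $\hat A_S$ is source proper, this neighborhood contains the graph of a positive smooth invariant function $\epsilon(x)$. Over a point $v$ near $S$ put
$$\Phi=m_{\epsilon}\circ u_{\epsilon},\qquad\epsilon=\epsilon(\pr(v)).$$
This is a morphism, because $\epsilon\circ\pr$ is constant on leaves. Its base map is the identity on $S$ and has invertible differential along $S$. Hence it is an open embedding on a neighborhood of $S$, which we may take to be saturated.

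Finally, compatibility with the anchors shows that the map induced on $\nu(S)$ is an automorphism of this representation of $\hat A_S$. We compose $\Phi$ with its inverse.
\end{proof}

When $S$ is a fixed point and $\hat A_S$ is a compact semisimple subalgebra of the isotropy, this is the embedding of a Levi factor obtained in \cite{mz} by the Nash--Moser method.

\section{Lie algebroids of compact type}

The target of a morphism played no role in the hypotheses above. We now exploit this by mapping a 2-acyclic algebroid onto one which is not 2-acyclic.

\subsection{Universal extensions and twists}\label{sub:twists}

A {\bf bundle of ideals} of a Lie algebroid is a subbundle which is contained in the kernel of the anchor and whose sections form an ideal. Equivalently, it restricts over each leaf to a subrepresentation of the adjoint representation.

\begin{definition}
A {\bf universal extension} of $A$ is a fiberwise surjective morphism $p:\hat A\to A$ covering the identity, such that $\hat A$ is 2-acyclic and the kernel $K_x$ is central in the isotropy $\hat\g_x$ for every $x$.
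\end{definition}

Fix such an extension, and let $\hat G$ be the source simply connected groupoid of $\hat A$. The kernel $K$ is a representation of $A$ on which the isotropy acts trivially. By Lemma \ref{lem:retraction} there is a retraction $\ell:\hat A\to K$ which is $\hat G$-equivariant on the isotropy. We fix one. Write $\tilde a\in\ker\ell$ for the lift of $a\in A$, and define $\omega\in\Omega^2(A;K)$ by
$$\omega(a,b)=\ell[\tilde a,\tilde b],\qquad\text{so that}\qquad\d\ell=-p^*\omega.$$
Over each leaf, $\ell$ splits the adjoint representation as $\hat\g=\g\oplus K$.

We denote by $\Tw(A)$ the vector space of bundle maps $c:K\to A$ which satisfy $\rho\circ c=0$ and are morphisms of representations $K\to\g$ over each leaf. Their values are central in the isotropy. Put
$$K_c=\{k-\widetilde{c(k)}:k\in K\}\subset\hat A.$$

\begin{lemma}\label{lem:twists}
With the above notation:
\begin{enumerate}[(i)]
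\item The bundles of ideals of $\hat A$ complementary to $\ker\ell$ are exactly the $K_c$, with $c\in\Tw(A)$.
\item The {\bf twist} $A_c=\hat A/K_c$ is isomorphic to the vector bundle $A$ with anchor $\rho$ and bracket $[a,b]+c(\omega(a,b))$. The projection $\hat A\to A_c$ is a universal extension.
\item If $A_c$ is integrable, then $(K_c)_x$ is the Lie algebra of a central torus of the identity component of $\hat G_x$. For given $x$ there are only countably many such subspaces.
\end{enumerate}
\end{lemma}

\begin{proof}
A complement of $\ker\ell$ has the form $K_c$ for a unique bundle map $c:K\to A$. It lies in the isotropy if and only if $\rho\circ c=0$. It is then a subrepresentation of $\g\oplus K$ if and only if $c$ is equivariant. This proves (i).

For (ii), note that $[\tilde a,\tilde b]=\widetilde{[a,b]}+\omega(a,b)$ is congruent modulo $K_c$ to the lift of $[a,b]+c(\omega(a,b))$, and that $K_c$ is central.

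For (iii), integrate $\hat A\to A_c$ to a morphism defined on $\hat G$. Its kernel at $x$ is a closed subgroup of the compact group $\hat G_x$, with Lie algebra $(K_c)_x$. Finally, a torus has countably many subtori.
\end{proof}

The next lemma explains the word universal.

\begin{lemma}\label{lem:universal}
For every representation $E$ of $A$, the map
$$\Hom_A(K,E)\to H^2(A;E),\qquad c\mapsto[c\circ\omega],$$
is an isomorphism.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:green} we have $H^1(\hat A;E)=H^2(\hat A;E)=0$. If $\gamma\in\Omega^2(A;E)$ is closed, write $p^*\gamma=\d\eta$. The equation $\d\eta(\cdot,K)=0$ says that $c=\eta|_K$ is equivariant. Moreover $\eta-c\ell=p^*\beta$ for some $\beta$, and then $\gamma=\d\beta-c\omega$. This proves surjectivity. If $c\omega=\d\beta$, then $c\ell+p^*\beta$ is closed, hence exact. Exact 1-forms vanish on $K$, so $c=0$.
\end{proof}

A universal extension of the restriction to an invariant submanifold always spreads to a neighborhood.

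\begin{proposition}\label{prop:local}
Let $S$ be an embedded invariant submanifold of $A$, and let $\hat A_S\to A_S$ be a universal extension. Then a saturated neighborhood of $S$ in $A$ is isomorphic to a twist $((A_S\ltimes\nu(S))|_U)_c$, where $U$ is a saturated open neighborhood of $S$ and $c$ vanishes along $S$. The isomorphism induces the identity on $A_S$ and on $\nu(S)$.
\end{proposition}

\begin{proof}
The map $\hat A_S\ltimes\nu(S)\to A_S\ltimes\nu(S)$ is a universal extension, with kernel $\pr^*K$ and retraction $\pr^*\ell$. Let $\Phi$ be given by Proposition \ref{prop:extension}. Along $S$ it is invertible on $\ker\pr^*\ell$, so after shrinking $U$ this holds everywhere. Its kernel is a bundle of ideals complementary to $\ker\pr^*\ell$, which equals $K$ along $S$. Now apply Lemma \ref{lem:twists}. The image of $U$ is saturated because the leaves of the restriction of $A$ to it are compact.
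\end{proof}

\subsection{Transitive algebroids and examples}

Let $A_L$ be a transitive Lie algebroid over a connected manifold $L$, and let $A_{\tilde L}$ be its pullback to the universal cover.

\begin{definition}
We say that $A_L$ is of {\bf compact type} if $\tilde L$ is compact, the isotropy Lie algebra admits an invariant inner product, and $H^1(A_{\tilde L})=0$. An arbitrary Lie algebroid is of compact type if its restriction to every leaf is.
\end{definition}

The construction in the next proof is a variant of the one in \cite{aa}.

\begin{proposition}\label{prop:transitive}
For a transitive Lie algebroid $A_L$ the following are equivalent:
\begin{enumerate}[(i)]
\item $A_L$ is of compact type.
\item $A_L$ has a universal extension.
\item $A_L$ is a quotient of the Atiyah algebroid of a principal bundle $P\to L$ whose total space is compact and simply connected.
\end{enumerate}
\end{proposition}

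\begin{proof}
Clearly (ii) implies (iii). Assume (iii), with structure group $H$. Then $\tilde L=P/H^0$ is compact, and the isotropy of $A_L$ is a quotient of the Lie algebra of the compact group $H$. A closed 1-form on $A_{\tilde L}$ pulls back to a closed $H^0$-invariant form on $P$. It has a primitive, which becomes invariant after averaging. So (i) holds.

Assume (i). The isotropy bundle is the sum $\z\oplus\s$ of its center and of a bundle of compact semisimple Lie algebras, and
$$A_L\cong(A_L/\z)\times_{TL}(A_L/\s).$$
The second factor is an extension of $TL$ by the flat bundle $\z$. Let $\mathcal H$ be the flat bundle over $L$ with fiber $H_2(\tilde L;\R)$. Since $\pi_1(L)$ is finite, for any flat bundle $E$ the space $H^2(L;E)$ is the space of parallel maps $\mathcal H\to E$. Let $\sigma\in\Omega^2(L;\mathcal H)$ be a closed form representing the identity, and let $q:\mathcal H\to\z$ be the class of the extension. For a suitable splitting we then have $A_L/\s=TL\oplus_{q\sigma}\z$.

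The map $q$ is onto. Otherwise a nonzero parallel functional on $\z$ over $\tilde L$ would kill $q\sigma$. It would define a closed 1-form on $A_{\tilde L}$ which is nonzero on the isotropy, and hence not exact. Therefore
$$\hat A_L=(A_L/\z)\times_{TL}(TL\oplus_\sigma\mathcal H)$$
maps onto $A_L$ with central kernel. It remains to see that $\hat A_L$ is 2-acyclic.

Over $\tilde L$, the adjoint representation identifies the first factor with the Atiyah algebroid of a principal $\Int(\s_x)$-bundle $Y_1$ of frames of $\s$. Let $\Lambda\subset H_2(\tilde L;\R)$ be the lattice of integral classes. The second factor is the Atiyah algebroid of a principal bundle $Y_2$ for the torus $H_2(\tilde L;\R)/\Lambda$, whose boundary map $\pi_2(\tilde L)=H_2(\tilde L;\Z)\to\Lambda$ is, up to sign, the natural one. This map is onto with finite kernel, so $Y_2$ is simply connected and $\pi_2(Y_2)$ is finite.

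The compact manifold $Y_1\times_{\tilde L}Y_2$ fibers over $Y_2$ with fiber $\Int(\s_x)$, so its first two homotopy groups are finite. Its universal cover $P$ is therefore compact, with $H^2(P;\R)=0$. Passing from $L$ to $\tilde L$ changes neither the monodromy groups nor the spaces of homotopy classes of algebroid paths issuing from a point. By \cite{cf1}, $\hat A_L$ is integrable, and $P$ is the source fiber of its source simply connected groupoid.
\end{proof}

If $A_L$ is integrable, the source fibers of a universal extension map onto the simply connected source fibers of $A_L$. So in this case compact type means that the latter are compact.

\begin{example}
A foliation is of compact type if and only if its leaves are compact with finite fundamental group. The algebroid of any action of a compact semisimple Lie group is of compact type. So are the cotangent algebroids of the Poisson manifolds of strong compact type of \cite{cfm}.
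\end{example}

\begin{example}\label{ex:am}
Let $L=S^2\times S^2$, with area forms $\sigma_1,\sigma_2$ of total area one on the factors. The algebroid $TL\oplus_{\sigma_1+\lambda\sigma_2}\R$ is of compact type for every $\lambda$, and it is integrable only for rational $\lambda$. Its universal extension is the Atiyah algebroid of $S^3\times S^3\to L$. The members of this family are the twists of the one with $\lambda=0$, whose source fiber is $S^3\times S^2$.
\end{example}

\begin{example}
Let $S$ be the unit sphere in the dual of a compact semisimple Lie algebra $\mathfrak k$, with its Lie--Poisson structure. Its cotangent algebroid is the quotient of $\mathfrak k\ltimes S$ by the conormal bundle, so it is of compact type. In general it is not integrable \cite{marcut2}.
\end{example}

\subsection{The global structure}

We can now prove the first half of Theorem \ref{thmz:structure}.

\begin{theorem}\label{thm:structure}
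A Lie algebroid is of compact type if and only if it has a universal extension.
\end{theorem}

\begin{proof}
One implication follows from Proposition \ref{prop:transitive}. Conversely, let $A$ be of compact type. Its leaves are compact, hence embedded. By Propositions \ref{prop:transitive} and \ref{prop:local} and Lemma \ref{lem:twists}(ii), each leaf has a saturated open neighborhood over which $A$ has a universal extension.

On such a neighborhood the leaves are the orbits of a source proper groupoid. So every leaf has arbitrarily small saturated neighborhoods, which support invariant bump functions. The leaf space is therefore Hausdorff, locally compact and second countable. Hence there is a cover of $M$ by saturated open sets $U_i$ with universal extensions $\hat A_i$, and a smooth invariant partition of unity $\chi_i$ subordinate to it.

Let $K_i$ and $\omega_i$ be the kernels and the cocycles of these extensions. By Lemma \ref{lem:universal}, over $U_i\cap U_j$ there is a unique map of representations $K_j\to K_i$ which sends $[\omega_j]$ to $[\omega_i]$. By uniqueness these maps are isomorphisms and satisfy the cocycle condition. So the $K_i$ glue to a representation $K$ of $A$, and $\omega_j-\omega_i=\d\beta_{ij}$ on $U_i\cap U_j$.

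Since the $\chi_j$ are invariant, the form $\omega=\sum_j\chi_j\omega_j\in\Omega^2(A;K)$ is closed, and
$$\omega|_{U_i}=\omega_i+\d\Big(\sum_j\chi_j\beta_{ij}\Big).$$
The extension $\hat A=A\oplus_\omega K$ is thus isomorphic to $\hat A_i$ over $U_i$. By Lie's second theorem, the source simply connected groupoids of the $\hat A|_{U_i}$ glue to a groupoid integrating $\hat A$. It is Hausdorff and source proper, because both properties can be checked on the open sets $s^{-1}(U_i)$.
\end{proof}

The groupoid $\hat G$ is proper, so it carries a 2-metric, and the induced metric on $M$ makes its orbits a singular Riemannian foliation \cite{dhf1}. Hence the leaves of any algebroid of compact type form a singular Riemannian foliation, whether or not the algebroid is integrable.

\subsection{Positive Ricci curvature}

A metric on the vector bundle $A$ has a Levi-Civita $A$-connection, given by the Koszul formula. It thus has a Ricci tensor and a geodesic flow on $A$, see \cite{boucetta}. Where $A$ is integrable, these are the Ricci tensor and the geodesic flow of the right invariant metrics on the source fibers. The next result completes the proof of Theorem \ref{thmz:structure}.

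\begin{theorem}
If $M$ is compact and $A\to M$ has a metric of positive Ricci curvature, then $A$ is of compact type.
\end{theorem}

\begin{proof}
Let $L$ be a leaf, let $E$ be a representation of $A_{\tilde L}$, and let $Y\subset E$ be an orbit. We claim that $Y$ is compact.

The action algebroid $B=A_{\tilde L}\ltimes Y$ is transitive. It inherits a metric whose Ricci curvature is bounded below by a positive constant. We give $Y$ the quotient metric. Over a contractible open set $O\subset Y$, the algebroid $B$ is the Atiyah algebroid of a trivial bundle $O\times H$ \cite{mackenzie}, and $O\times H\to O$ is a Riemannian submersion. So the geodesics of $Y$ are the projections of the geodesics of $B$ orthogonal to the isotropy.

A geodesic of $B$ is a geodesic of $A$, together with a lift of its base path to $\tilde L$ and a parallel section of $E$ along it. Geodesics of $A$ exist for all time, as $M$ is compact. Hence $Y$ is complete. A minimizing segment of $Y$ has a contractible neighborhood $O$, and its horizontal lift to $O\times H$ is minimizing. By the second variation argument of Myers its length is bounded by a constant. This proves the claim.

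Taking $E=0$ shows that $\tilde L$ is compact. Taking the adjoint representation shows that $\Int(\g_x)$ has bounded orbits, so it preserves an inner product. Finally, a closed 1-form $\alpha$ on $A_{\tilde L}$ defines the representation $\d+\left(\begin{smallmatrix}0&\alpha\\0&0\end{smallmatrix}\right)$ on the trivial bundle of rank two. Its orbits are bounded only if $\alpha$ vanishes on the isotropy. Then $\alpha$ comes from a closed form on $\tilde L$, and it is exact.
\end{proof}

\section{Deformations and linearization}

\subsection{Nearby Lie algebroids}\label{sub:nearby}

The two theorems of this subsection together give Theorem \ref{thmz:moduli}.

\begin{theorem}\label{thm:moduli}
Let $A$ be of compact type over a compact manifold. Every structure $A'$ which is $C^1$-close to $A$ is isomorphic to $A_c$ for some $c\in\Tw(A)$, and so it is of compact type. Moreover $c\to0$ in $C^k$ when $A'\to A$ in $C^k$.
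\end{theorem}

\begin{proof}
Let $p:\hat A\to A$ be a universal extension. By Theorem \ref{thm:stability}(a) there is a morphism $u:\hat A\to A'$ which is $C^1$-close to $p$. It covers a diffeomorphism and is invertible on $\ker\ell$. So $A'\cong\hat A/\ker u$, and $\ker u=K_c$ by Lemma \ref{lem:twists}. The convergence of $c$ follows from that of $u$.
\end{proof}

Suppose now that $A$ is the algebroid of a compact groupoid $G$ with simply connected source fibers $P_x$. Then $p$ integrates to $\hat G\to G$, and $\hat P_x\to P_x$ is a principal bundle for a compact group with Lie algebra $K_x$. This group is connected, since $P_x$ is simply connected, so it is a torus $T_x$. After trivializing $t^*K$ by the adjoint action, $\ell$ becomes a connection on this bundle, with curvature $-\omega$. The boundary map $\pi_2(P_x)\to\pi_1(T_x)$ is onto with finite kernel, because $\hat P_x$ is simply connected and $\pi_2(\hat P_x)$ is finite. Hence the periods of $\omega$ define an isomorphism of representations of $G$,
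\begin{equation}\label{eq:periods}
H_2(P_x;\R)\cong K_x.
\end{equation}

\begin{theorem}
Let $A$ be the algebroid of a compact groupoid $G$ with simply connected source fibers. Then $c\mapsto[c\omega]$ is an isomorphism $\Tw(A)\to\Hdef(A)$, and the following are equivalent:
\begin{enumerate}[(i)]
\item Every structure $C^1$-close to $A$ is isomorphic to $A$.
\item Every structure $C^\infty$-close to $A$ is integrable.
\item $\Hdef(A)=0$.
\item $\Hom_{G_x}(H_2(P_x;\R),\g_x)=0$ whenever $G_x$ acts trivially on $\nu_x$.
\end{enumerate}
\end{theorem}

\begin{proof}
We regard an $A$-valued form as a derivation which vanishes on functions. On forms with values in $\ker\rho$, the operator $D$ is given over each leaf by the differential of the adjoint representation. In particular $c\omega$ is a cocycle.

To prove surjectivity, let $\gamma\in C^2(\id_A)$ be a cocycle. By Proposition \ref{prop:green} its pullback to $C^2(p)$ is exact, say $p^*\gamma=Dv$. Contracting $v$ with elements of $K$ defines a bundle map $c:K\to A$, and $v-c\ell=p^*X$ for some $X\in C^1(\id_A)$. Thus $D(c\ell)=p^*(\gamma-DX)$ has zero contraction with $K$. Evaluated on functions, this says that $\rho\circ c=0$. Over each leaf we then have $D(c\ell)=\nabla c\wedge\ell-p^*(c\omega)$, and contracting with $K$ gives $\nabla c=0$. So $c\in\Tw(A)$ and $\gamma=DX-c\omega$.

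To prove injectivity, trivialize $s$ near $x$. The derivative of the morphisms $\theta_y$ along a curve $y(\tau)$ through $x$ is a cocycle in $C^1(\theta_x)$, whose image in $H^0(P_x;t^*\nu)=\nu_x$ is the class of $\dot y(0)$. By Lemma \ref{lem:sequence}, the map $H^2(P_x;\g_x)\to H^2(C(\theta_x))$ is therefore injective. If $c\omega$ is exact, it follows that $c_x$ kills the periods of $\omega$. By \eqref{eq:periods}, $c_x=0$.

Now (iii) implies (i) by Theorem \ref{thm:moduli}, and (i) clearly implies (ii). If $c\in\Tw(A)$ is nonzero at $x$, the subspaces $(K_{\tau c})_x$, $\tau\in\R$, are distinct. By Lemma \ref{lem:twists}(iii), $A_{\tau c}$ is integrable for at most countably many $\tau$. So (ii) implies (iii).

Finally, $G$ is isomorphic to its linear model on a saturated neighborhood of each orbit \cite{dhf1}. By the principal orbit theorem the points in (iv) are therefore dense, and (iv) implies $\Tw(A)=0$. Conversely, near the orbit $O$ of such a point $G$ is the product of $G_O$ with a ball. A nonzero equivariant map $H_2(P_x;\R)\to\g_x$ extends equivariantly over $O$, and then constantly over the ball. Multiplying by a bump function we obtain a nonzero element of $\Tw(A)$.
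\end{proof}

\subsection{The Linearization Theorem for Lie algebroids}

We say that $A$ is {\bf linearizable} around an embedded invariant submanifold $S$ if $A$ and $A_S\ltimes\nu(S)$ are isomorphic over neighborhoods of $S$, by an isomorphism which induces the identity on $A_S$ and on $\nu(S)$. The following is Theorem \ref{thmz:linear}.

\begin{theorem}\label{thm:linear}
Let $S$ be an embedded invariant submanifold of a Lie algebroid $A$.
\begin{enumerate}[(i)]
\item If $A_S$ is of compact type, then around $S$ the algebroid $A$ is isomorphic to a twist of its linear model by a map $c$ which vanishes along $S$.
\item If $A_S$ is the algebroid of a source proper groupoid with simply connected source fibers, then $A$ is linearizable around $S$ if and only if its restriction to some neighborhood of $S$ is integrable.
\item If $A_S$ is 2-acyclic, then $A$ is linearizable around $S$.
\end{enumerate}
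In all cases the neighborhoods can be taken to be saturated.
\end{theorem}

\begin{proof}
Part (i) follows from Theorem \ref{thm:structure} and Proposition \ref{prop:local}. In (iii) the identity of $A_S$ is a universal extension, so $K=0$ and there is no twist.

In (ii) the linear model is integrable, which gives one implication. For the other, shrink the neighborhood $U\subset\nu(S)$ in (i) until the twist is integrable and $U$ is fiberwise star-shaped. Let $\hat G$ be the groupoid of the universal extension of $A_S$, and let $v\in U$ lie over $x\in S$. In $\hat G\ltimes\nu(S)$, the points $\tau v$ with $0<\tau\leq1$ all have the same isotropy group, the stabilizer of $v$ in $\hat G_x$. By Lemma \ref{lem:twists}(iii), the subspaces $(K_c)_{\tau v}\subset\hat\g_x$ take only countably many values. They vary continuously, so they are constant, and equal to their limit $K_x$ at $\tau=0$. Hence $c=0$.
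\end{proof}

Twisting does not change the anchor. So under hypothesis (i) the singular foliation of $A$ is always linearizable. Letting $\lambda$ in Example \ref{ex:am} depend on a transverse coordinate shows that the algebroid itself need not be.

\subsection{Poisson structures}

Let $\pi$ be a Poisson structure on $M$. A morphism $\mu:\hat A\to T^*M$ to its cotangent algebroid which covers the identity satisfies $\pi^\sharp\circ\mu=\rho$, together with
\begin{equation}\label{eq:im}
\langle\mu a,\rho b\rangle=-\langle\mu b,\rho a\rangle,\qquad
\mu[a,b]=\mathcal L_{\rho a}\mu b-i_{\rho b}\d\mu a.
\end{equation}
These are the equations of an infinitesimally multiplicative 2-form \cite{bcwz}. They are linear in $\mu$ and do not involve $\pi$. This lets us join two Poisson structures by a path and apply Moser's argument.

\begin{lemma}\label{lem:moser}
Let $\hat A\to M$ be 2-acyclic, and let $\mu_0,\mu_1$ be morphisms covering the identity from $\hat A$ to the cotangent algebroids of $\pi_0,\pi_1$. Assume that $\mu_\tau=(1-\tau)\mu_0+\tau\mu_1$ is fiberwise onto for $0\leq\tau\leq1$.
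\begin{enumerate}[(i)]
\item There is a smooth path of Poisson structures $\pi_\tau$ for which the $\mu_\tau$ are morphisms.
\item Let $\eta\in\Omega^1(\hat A)$ be the primitive of $\mu_1^*\pi_1-\mu_0^*\pi_0$ given by Proposition \ref{prop:green}. If $\eta$ vanishes on every $\ker\mu_\tau$, then $\dot\pi_\tau=\mathcal L_{X_\tau}\pi_\tau$ for the vector fields defined by $\eta=\mu_\tau^*X_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\mu_\tau$ satisfies \eqref{eq:im}. By the first equation and surjectivity, $\ker\mu_\tau\subset\ker\rho$, and $\pi_\tau^\sharp\circ\mu_\tau=\rho$ defines a smooth path of bivector fields. By the second equation, $\mu_\tau$ sends the bracket of $\hat A$ to the Koszul bracket of $\pi_\tau$. So $\pi_\tau^\sharp$ preserves brackets, and $\pi_\tau$ is Poisson.

We have $(\mu_\tau^*\pi_\tau)(a,b)=\langle\mu_\tau b,\rho a\rangle$. Differentiating $\pi_\tau^\sharp\mu_\tau a=\rho a$ and pairing with $\mu_\tau b$, we find
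$$(\mu_\tau^*\dot\pi_\tau)(a,b)=\langle\dot\mu_\tau a,\rho b\rangle=-\langle\dot\mu_\tau b,\rho a\rangle=-\d\eta(a,b).$$
The differential of a vector field $X$ in the cotangent algebroid of $\pi_\tau$ is $-\mathcal L_X\pi_\tau$. Hence $\mu_\tau^*\dot\pi_\tau=\mu_\tau^*(\mathcal L_{X_\tau}\pi_\tau)$, which proves (ii).
\end{proof}

In case (ii) the flow of $-X_\tau$ carries $\pi_0$ to $\pi_1$ wherever it is defined up to time one.

\begin{theorem}[Local Torelli theorem]\label{thm:torelli}
Let $(M,\pi)$ be a compact Poisson manifold whose cotangent algebroid is of compact type. To every Poisson structure $\pi'$ which is $C^2$-close to $\pi$ one can assign a diffeomorphism $f_{\pi'}$, $C^1$-close to the identity, so that:
\begin{enumerate}[(i)]
\item $f_{\pi'}^*\pi'$ has the same leaves as $\pi$.
\item If $f_{\pi'}^*\pi'$ and $f_{\pi''}^*\pi''$ induce cohomologous symplectic forms on every leaf, then $\pi'$ and $\pi''$ are isomorphic.
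\item If the Poisson cohomology $H^2_\pi(M)$ vanishes, then $\pi'$ is isomorphic to $\pi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $p:\hat A\to T^*M$ be a universal extension. The cotangent algebroid of $\pi'$ is $C^1$-close to that of $\pi$. By Theorem \ref{thm:stability}(a) it receives a morphism $u$ from $\hat A$ which is $C^1$-close to $p$. Let $f_{\pi'}$ be its base map. Then $(\d f_{\pi'})^*\circ u$ is a morphism to the cotangent algebroid of $f_{\pi'}^*\pi'$ which covers the identity and is $C^0$-close to $p$. It is fiberwise onto, which proves (i).

Let $\mu_0,\mu_1$ be the morphisms obtained in this way from $\pi'$ and $\pi''$. All the $\mu_\tau$ are $C^0$-close to $p$, hence invertible on $\ker\ell$. By Lemma \ref{lem:moser} it is enough to show that $\eta$ vanishes on $\ker\mu_\tau$.

In case (ii), over each leaf $L$ we have $\d\eta=\rho^*\d\beta$ for some $\beta\in\Omega^1(L)$. Since $H^1(\hat A_L)=0$, the form $\eta-\rho^*\beta$ is exact. So $\eta$ vanishes on the whole isotropy.

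In case (iii), take $\pi''=\pi$. The form $\d\eta$ vanishes when one argument is in the isotropy, so $\eta$ restricts to an invariant functional on $\ker\mu_\tau$. By Lemma \ref{lem:twists}(i) this representation is isomorphic to $K$. By Lemma \ref{lem:universal} the space of invariant functionals on $K$ is $H^2_\pi(M)=0$.
\end{proof}

We end with the corresponding statement around a submanifold. For compact $S$ it is known by \cite{cma,marcut1,fm}.

\begin{corollary}
Let $\pi_0$ and $\pi_1$ be Poisson structures with the same first jet along an embedded Poisson submanifold $S$, not necessarily compact. If the algebroid $T^*_SM$ is 2-acyclic, then $\pi_0$ and $\pi_1$ are isomorphic around $S$ by a diffeomorphism which fixes $S$ pointwise.
\end{corollary}

\begin{proof}
The two cotangent algebroids have the same linear model. By Theorem \ref{thm:linear}(iii), over a saturated neighborhood $U$ of $S$ in $\nu(S)$ there are open embeddings of algebroids $\Phi_i$ from this model to $(T^*M,\pi_i)$, covering maps $f_i$. Put $\mu_i=(\d f_i)^*\circ\Phi_i$, a morphism to the cotangent algebroid of $f_i^*\pi_i$.

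Along $S$, both $\mu_i$ induce the identity on the conormal bundle and on the quotient $T^*S$. So after shrinking $U$ all the $\mu_\tau$ are invertible, and Lemma \ref{lem:moser} applies. The forms $\mu_i^*(f_i^*\pi_i)$ agree along $S$, so $\eta$ and $X_\tau$ vanish there. The flow of $-X_\tau$ therefore fixes $S$ and is defined up to time one near $S$.
\end{proof}

A simply connected compact Lie group has vanishing second real cohomology. Taking $S$ to be a point, we recover Conn's theorem: a Poisson structure is linearizable at any zero whose isotropy Lie algebra is compact semisimple.

\appendix

\section{Analysis on the source fibers}

We collect here two tools for a source proper groupoid $G\toto M$ with algebroid $A$. A metric on $A$ induces, through the forms $\theta_x$, Riemannian metrics on the compact manifolds $P_x$ for which right translations are isometries.

\subsection{Green operators}

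Let $E$ be a graded vector bundle over $M$ with a metric. Let $D$ be a differential on $\Omega(A;E)$ which in local frames is $\d$ plus terms of order zero. Our examples are the complexes of representations and the deformation complexes of Section \ref{sub:equation}. Such a $D$ pulls back to an elliptic complex $(\Omega(P_x;t^*E),D_x)$ on each source fiber. For representations, the following construction is the one behind the Tame Vanishing Lemma of \cite{marcut1}, and the resulting vanishing of cohomology goes back to \cite{crainic}.

\begin{proposition}\label{prop:green}
Suppose that every $D_x$ is exact in total degree $k$, and put $h_x=D_x^*\Delta_x^{-1}$ in that degree.
\begin{enumerate}[(i)]
\item The $h_x$ commute with right translations. In local trivializations, $h_x$ is a smooth family of bounded operators on continuous sections, and $\Delta_x^{-1}$ is a smooth family of bounded operators on $L^2$.
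\item Every cocycle $w\in\Omega(A;E)$ of total degree $k$ has a smooth primitive, which vanishes over each orbit over which $w$ vanishes.
\end{enumerate}
In particular, $H^1(A;E)=H^2(A;E)=0$ for every representation $E$ of a 2-acyclic algebroid.
\end{proposition}

\begin{proof}
Right translations preserve the differentials and the metrics, hence also the $h_x$. Trivialize $s$ locally, with fiber $P$, and trivialize the bundles in the direction of the base. The Laplacians then form a smooth family of elliptic operators on $P$. By the Hodge theorem and elliptic regularity they are isomorphisms $W^{2,q}\to L^q$ in degree $k$, for $1<q<\infty$. Inversion of operators is smooth, so $h_x:L^q\to W^{1,q}$ depends smoothly on $x$. For $q>\dim P$ we have continuous inclusions $W^{1,q}\subset C^0\subset L^q$, which gives (i).

Let $w_x$ be the pullback of a cocycle $w$. The difference $w_x-D_xh_xw_x=D_x^*D_x\Delta_x^{-1}w_x$ is both closed and coexact, so it is zero. The family $h_xw_x$ is right invariant, so it is the pullback of the section $x\mapsto(h_xw_x)(1_x)$. This section is smooth by (i), and it is the required primitive.

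For the last statement, note that a flat bundle over a simply connected $P_x$ is trivial.
\end{proof}

\subsection{An equivariant retraction}

The groupoid does not act on $A$, but it has a quasi-action which restricts to the adjoint action on the isotropy. We average with it, as in the appendix of \cite{dhf1}.

\begin{lemma}\label{lem:retraction}
Suppose that the source fibers are connected, and let $K\subset A$ be a bundle of ideals. There is a smooth bundle map $\ell:A\to K$ such that $\ell|_K=\id$ and $\ell(\Ad_ga)=\Ad_g\ell(a)$ for all $g\in G$ and $a\in\g_{s(g)}$.
\end{lemma}

\begin{proof}
Choose a complement of $\ker\d s$ in $TG$. For $a\in A_{s(g)}$, the vector $a-\rho(a)$ at the unit is tangent to the target fiber. Translate it on the left by $g$, project it to $\ker\d s$, and translate it on the right by $g^{-1}$. This defines linear maps $\lambda_g:A_{s(g)}\to A_{t(g)}$ which are smooth in $g$ and equal to $\Ad_g$ on the isotropy. They preserve $K$, because the source fibers are connected.

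Let $\ell_0:A\to K$ be any retraction, and put
$$\ell(a)=\int_{P_x}\Ad_g^{-1}\ell_0(\lambda_ga)\,\d g,\qquad a\in A_x,$$
where $\d g$ is the Riemannian measure normalized to total mass one. This is a smooth retraction onto $K$. It is equivariant on the isotropy because the measures are right invariant.
\end{proof}

\end{document}
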